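# The Forni–Goldman flow is hyperbolic and Bernoulli over every stratum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forni and Goldman lifted the Teichmüller flow to the flat bundle of character varieties of a compact Lie group $G$, and proved that the lift is mixing over the top stratum. We prove that the lift is non-uniformly hyperbolic and Bernoulli, for every compact connected $G$ and over every component of every stratum. For simple $G$ its fibre Lyapunov spectrum is simple. For $SU(2)$ and related groups we also prove that the mapping class group has a spectral gap on the character variety, and that the lift mixes exponentially over the top stratum and over all strata of abelian differentials.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$ with fundamental group $\pi$. Let $G$ be a compact connected Lie group, and let $X$ be a component of $\mathrm{Hom}(\pi,G)/G$, with symplectic form $\omega$ and symplectic probability measure $\nu$.

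Let $\mathcal Q$ be a component of a stratum of unit-area holomorphic quadratic differentials, squares of abelian differentials being allowed. Choose a component $\widetilde{\mathcal Q}$ of its preimage over Teichmüller space. The stabilizer $\Gamma_{\mathcal Q}<\mathrm{Mod}(S)$ of $\widetilde{\mathcal Q}$ is the *monodromy group*. The group $SL(2,\mathbb R)$ acts on
$$\mathcal E=(\widetilde{\mathcal Q}\times X)/\Gamma_{\mathcal Q}$$
and preserves the probability measure that is locally the product of Masur–Veech measure and $\nu$. Let $\Phi_t$ be the diagonal flow. Its *fibre exponents* are its Lyapunov exponents along $TX$.

**Previous results.**

- Forni and Goldman [FG] stated that $\Phi$ is always mixing. Gadre and Matheus observed that the proof applies only to the top stratum, where $\Gamma_{\mathcal Q}=\mathrm{Mod}(S)$. Forni, Goldman, Lawton and Matheus [FGLM] record this correction and pose the remaining strata as an open problem. For these strata $\Gamma_{\mathcal Q}$ can have infinite index.
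- Forni and Goldman asked whether $\Phi$ is non-uniformly hyperbolic, and hence Bernoulli. For tori, hyperbolicity follows from work on the Kontsevich–Zorich cocycle [Fo, AV1, BDGGS]. For nonabelian $G$, the best result I know is [FGLM]. It proves hyperbolicity for $G=SU(2)$ and two singular measures, carried by special representations over two Teichmüller curves.
- The flow on the base $\mathcal Q$ is exponentially mixing [AGY, AR]. I know of no earlier rate of mixing for nonabelian $G$.

**Theorem A.** *For all $g$, $G$, $X$ and $\mathcal Q$ as above:*

1. *$\Phi$ is mixing.*
2. *No fibre exponent vanishes. If the Lie algebra of $G$ is simple, every fibre exponent has multiplicity one.*
3. *$\Phi$ is a Bernoulli flow.*

Part 1 solves the problem in [FGLM]. Since the base flow is non-uniformly hyperbolic [Ve], part 2 answers the question in [FG]. Parts 2 and 3 are new even for $SU(2)$ and the top stratum.

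**Theorem B.** *Suppose that every simple factor of the Lie algebra of $G$ is $\mathfrak{su}(2)$. Suppose that $\mathcal Q$ is the top stratum or a component of a stratum of abelian differentials. Then:*

1. *$\Gamma_{\mathcal Q}$, and hence $\mathrm{Mod}(S)$, has no almost invariant vectors in $L^2_0(X)$.*
2. *$SL(2,\mathbb R)$ has a spectral gap on $L^2_0(\mathcal E)$. Hence $\Phi$ mixes exponentially for $L^2$ observables that are Hölder along $SO(2)$. In particular, there are $C,c>0$ such that all $SO(2)$-invariant $\psi,\psi'\in L^2_0(\mathcal E)$ satisfy*
$$|\langle\psi\circ\Phi_t,\psi'\rangle|\le Ce^{-c|t|}\|\psi\|_2\|\psi'\|_2 .$$

I do not claim Theorem B for other groups or strata.

**Method and credits.** The main step (§§2–4) shows that $\Gamma_{\mathcal Q}$ is ergodic on $X$ and that, for simple $G$, its derivative cocycle has the full symplectic group as algebraic hull. Passing from Dehn twists to twist flows is Goldman's idea; see [GX, PX]. Related arguments for subgroups appear in [FuM, Ba]. Section 5 follows the invariance-principle method of [Le2, AV2]; compare [BF, Theorem 5.3]. Section 6 is a relative form of an argument of Ledrappier [Le1]. The microlocal step in §7 is related to [DD].

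## 2. Twists on character varieties

### 2.1. Conventions

For $G$ simply connected and $z$ central, put
$$X_z=\Big\{(A_i,B_i)\in G^{2g}:\prod[A_i,B_i]=z\Big\}\Big/G .$$
The group $\mathrm{Mod}(S,*)$ acts on $X_z$. Its point-pushing subgroup acts through the finite group $H^1(S;\langle z\rangle)$, and the quotient is a component of the character variety of $G/\langle z\rangle$. A subgroup of $\mathrm{Mod}(S)$ always acts on $X_z$ through its full preimage, and curves are drawn in $S\setminus\{*\}$.

Every $X$ from §1 is an equivariant finite quotient of a product of spaces $X_z$ for simple groups and copies of $H^1(S;\mathbb R/\mathbb Z)$. For the torus factors we use the following theorem of [BDGGS], which extends [Fo, AV1]:

> **(KZ)** The image of $\Gamma_{\mathcal Q}$ in $Sp(H^1(S;\mathbb R))$ is Zariski dense, and the exponents of $H^1(S;\mathbb R)$ over $\mathcal Q$ are simple and nonzero.

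Until the end of §4, $G$ is simply connected and $X=X_z$. Let $T$ be a maximal torus, of dimension $r$. We write $Av$ for $\mathrm{Ad}(A)v$, $\mathfrak g^A$ for the fixed space of $A$, and $p_A$ for the orthogonal projection onto $\mathfrak g^A$. The element $A$ is *regular* if $\dim\mathfrak g^A=r$. In that case gradients of characters span $\mathfrak g^A$.

The representations with finite centralizer form a connected real-analytic manifold of full measure, and $T_xX=H^1(S;\mathfrak g_\rho)$ for almost every $x=[\rho]$ [Go1, Ram]. So a maximal-rank condition holds almost everywhere once it holds at one such representation. The same principle applies on $G^k$.

Let $n\in N(T)$ represent a Coxeter element. Then $n-1$ is invertible on $\mathfrak t$, so $t\mapsto[n,t]$ maps $T$ onto $T$. In particular every element of $G$ is a commutator.

A *handle* is an embedded one-holed torus. Curves are simple and essential, and are considered up to isotopy.

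### 2.2. Generic representations

**Lemma 1.** *Let $G$ be simple. For almost all $A,B,C\in G$:*

(a) *$\mathfrak g^A,\mathfrak g^B,\mathfrak g^C$ are linearly independent.*

(b) *$\big(\sum_{m\in\mathbb Z}\mathfrak g^{BA^m}\big)^\perp=(B-1)\mathfrak g^A$.*

(c) *The symmetric operators $P_m=p_Ap_{BA^m}|_{\mathfrak g^A}$ are invertible, have simple spectrum, and together generate $\mathrm{End}(\mathfrak g^A)$.*

*Proof.* One example suffices for each condition. In (b) and (c) we take $A$ to generate a dense subgroup of $T$. By openness we may then use arbitrary elements $Bt$, $t\in T$, in place of the $BA^m$.

(a) The three elements of a principal $\mathfrak{sl}_2$-triple in $\mathfrak g_{\mathbb C}$ are regular. Their centralizers lie in $\mathfrak n_+$, $\mathfrak t_{\mathbb C}$ and $\mathfrak n_-$, so they are independent. By Zariski density, some three Cartan subalgebras of $\mathfrak g$ are independent.

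(b) We have $(B-1)\mathfrak g^A=(BA^m-1)\mathfrak g^A\perp\mathfrak g^{BA^m}$, and this space has dimension $r$ by (a). So we need an example in which the sum has codimension at most $r$.

Put $Y=\sum_{\alpha\text{ simple}}e_\alpha+\sum_{\alpha>0}e_{-\alpha}$. By Kostant [Ko], $Y+h$ is regular for every $h\in\mathfrak t_{\mathbb C}$. Let $Z$ be Killing-orthogonal to the centralizers of all the $Y+h$. Since $\mathrm{ad}(Y+h)$ has constant rank, there is a polynomial map $\eta:\mathfrak t_{\mathbb C}\to\mathfrak g_{\mathbb C}$ with
$$[Y+h,\eta(h)]=Z .$$
Choose $\eta$ of least degree $d$, with homogeneous parts $\eta_j$. Then $[h,\eta_d(h)]=0$, so $\eta_d$ takes values in $\mathfrak t_{\mathbb C}$.

Suppose $d>0$. Then $[Y,\eta_d]+[h,\eta_{d-1}]=0$. Its $e_{-\alpha}$-component shows that $\alpha$ divides $\alpha(\eta_d)$. Thus the vector field $\eta_d$ is tangent to every root hyperplane. So are the gradients of the basic invariant polynomials $I_1,\dots,I_r$, and their determinant is a nonzero multiple of $\prod_{\alpha>0}\alpha$. Cramer's rule gives $\eta_d=\sum q_i\nabla I_i$ with homogeneous polynomials $q_i$ (this is Saito's argument). Then $\eta-\sum q_i(h)\nabla I_i(Y+h)$ is a solution of smaller degree, a contradiction.

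Hence $d=0$ and $Z\in[Y,\mathfrak t_{\mathbb C}]$. So the centralizers of finitely many regular elements $Y+h_j$ span a subspace of codimension at most $r$. By Zariski density the same holds for some real $Y\in\mathfrak g$ and $h_j\in\mathfrak t$. Take $B=\exp\epsilon Y$ and $t_j=\exp\epsilon h_j$. As $\epsilon\to0$, $\mathfrak g^{Bt_j}$ tends to the centralizer of $Y+h_j$, which gives the example.

(c) Let $Y$ be a sum of unit vectors, one in each real simple root plane. Take $B=\exp\epsilon Y$ and $t\in T$ regular. Then $\mathfrak g^{Bt}=\exp(\epsilon Y'+O(\epsilon^2))\,\mathfrak t$, where $Y'\perp\mathfrak t$ and $(1-t)Y'=Y$. Therefore
$$\epsilon^{-2}\big(1-p_Ap_{Bt}|_{\mathfrak t}\big)\longrightarrow\sum_{\alpha\text{ simple}}|1-t^\alpha|^{-2}\,\alpha\otimes\alpha .$$
The weights range independently over $[1/4,\infty)$. Widely separated weights give simple spectrum. Finitely many choices of weights span all the $\alpha\otimes\alpha$, and these generate $\mathrm{End}(\mathfrak t)$ because the Dynkin diagram is connected. Invertibility is clear for small $\epsilon$. Finally, $(A,BA^m)$ is Haar distributed, so the assertions about a single $P_m$ hold for every $m$. ∎

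If $\rho(\gamma)$ is regular, it is conjugate to a unique element $\theta_\gamma(x)\in T$ in the exponential of the open alcove.

**Lemma 2.** (a) *Let $\Sigma\subsetneq S$ be a connected subsurface whose complementary components all have positive genus. Restriction to the free group $\pi_1\Sigma$ pulls back conjugation-invariant Haar-null sets to null sets.*

(b) *For disjoint, distinct curves $\delta_1,\dots,\delta_k$, the vector $(\theta_{\delta_i})\in T^k$ is defined almost everywhere and has an absolutely continuous law.*

*Proof.* We may assume that $G$ is simple. For any subsurface $\Sigma$ there is an exact sequence
$$H^1(S;\mathfrak g_\rho)\to H^1(\Sigma;\mathfrak g_\rho)\to H_0(S\setminus\Sigma;\mathfrak g_\rho).$$
So restriction is a submersion wherever $\rho$ has finite centralizer on each complementary component. Restriction to a handle is onto $G^2$, because every element is a commutator. Thus almost every $\rho$ has finite centralizer on every handle, which proves (a).

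For (b), apply the sequence to a neighbourhood of a pants decomposition. It suffices to show that almost every $\rho$ has finite centralizer on a given pair of pants. This follows from (a) and Lemma 1(a), except in two cases.

If the pants is a handle cut along a curve, its holonomy is generated by $A$ and $BAB^{-1}$ with $(A,B)$ generic, and two generic Cartan subalgebras meet trivially. In the other case $g=2$ and the pants group is $\langle a_1,a_2\rangle$ in standard generators. Then an example is $A_1=n$, $B_1\in T$ with $[n,B_1]=z$, $A_2\in T$ regular, and $B_2=1$. ∎

### 2.3. Twist tori

We recall Goldman's twist flows [Go2]. Where $\rho(\gamma)$ is regular, its centralizer is identified with $T$. Regluing along $\gamma$ defines a symplectic action of $T$, the *twist torus* of $\gamma$. The Dehn twist acts by $\tau_\gamma x=\theta_\gamma(x)\cdot x$.

The tangent space to the orbit is $L_\gamma=\{\gamma\otimes v:v\in\mathfrak g^{\rho(\gamma)}\}$, where $\gamma\otimes v$ is the Poincaré dual of the twisted cycle. We have
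$$\omega(\gamma\otimes v,u)=\pm\langle v,u(\gamma)\rangle,\qquad \omega(a\otimes v,b\otimes w)=\pm\langle v,w\rangle\ \text{ if $a,b$ meet once.}$$
Disjoint curves give $\omega$-orthogonal spaces and commuting tori.

Put $N_\gamma u=\gamma\otimes p_{\rho(\gamma)}u(\gamma)$. Under $\mathfrak{sp}(T_xX)\cong\mathrm{Sym}^2T_xX$, this is a nonzero multiple of $\sum(\gamma\otimes e_i)^2$, for an orthonormal basis $e_i$ of $\mathfrak g^{\rho(\gamma)}$.

A *multitwist* is a product $M=\prod\tau_{\delta_i}^{n_i}$ with $n_i\ne0$ and with disjoint, distinct *components* $\delta_1,\dots,\delta_k$. Put $\theta=(\theta_{\delta_i}(x)^{n_i})\in T^k$ and $N=\sum n_iN_{\delta_i}$. Then $N^2=0$, and the chain rule gives
$$M^mx=\theta^m\cdot x,\qquad D_xM^m=D_x(\theta^m)\circ(1+mN).\tag{1}$$
Here $D_x(\theta^m)$ is the derivative of a fixed torus element. By Lemma 2(b), $\theta$ generates a dense subgroup of $T^k$ for almost every $x$.

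In the next two lemmas $G$ is simple.

**Lemma 3.** *Let $\delta$ and $b$ meet once. Let $W\subset TX$ be a measurable field of subspaces that contains $L_b$ and is invariant under $\tau_b$ and under the twist torus of $\delta$. Then, almost everywhere, each $u$ in the symplectic complement $W^\omega$ restricts to zero on the handle spanned by $\delta$ and $b$. In particular $L_\delta\subset W$.*

*Proof.* Let $A=\rho(\delta)$ and $B=\rho(b)$. Represent $u$ by a cocycle with $v=u(\delta)\in\mathfrak g^A$. Twisting along $\delta$ replaces $(A,B)$ by $(A,Bt)$, with $t$ in the centralizer of $A$. It does not change $u(\delta)$ or $u(b)$. Since $W^\omega\subset L_b^\omega$ along the orbit, $u(b)\perp\mathfrak g^{Bt}$ whenever $Bt$ is regular.

By Lemma 1(b), $u(b)\in(B-1)\mathfrak g^A$. Subtracting a coboundary, we get $u(b)=0$ and $u(\delta)=v\in\mathfrak g^A$.

By $\tau_b$-invariance, the same class has a representative $u'$ with $u'(b)=0$ and $v'=u'(\delta b)\in\mathfrak g^{AB}$. The difference $u-u'$ is the coboundary of some $w\in\mathfrak g^B$. Hence
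$$v-v'=(1-AB)w=(1-A)w .$$
This vector is orthogonal to both $v$ and $v'$, so it vanishes. Thus $v\in\mathfrak g^A\cap\mathfrak g^{AB}=0$. ∎

**Lemma 4.** *For almost every $x$, a class $u\in T_xX$ that restricts to zero on every handle is zero.*

*Proof.* The cocycle $u$ defines an affine action of $\pi$ on $\mathfrak g$, in which each handle group has a unique fixed point.

Let $g\ge3$. Take a chain of $2g$ curves, and three consecutive curves $a,b,c$ in it. With suitable orientations, $\langle a,b\rangle$, $\langle b,c\rangle$ and $\langle ab,c\rangle$ are handle groups. The differences of their fixed points lie in $\mathfrak g^{\rho(b)}$, $\mathfrak g^{\rho(c)}$ and $\mathfrak g^{\rho(ab)}$, and they sum to zero. By Lemmas 2(a) and 1(a), the fixed points coincide. So the flat sections of the affine bundle over consecutive handles glue along the whole chain. The complement of the chain is a disc, so $u=0$.

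Let $g=2$ and $C=[A_1,B_1]$. We may assume that $u$ is zero on $\langle a_1,b_1\rangle$ and is the coboundary of some $w\in\mathfrak g^C$ on $\langle a_2,b_2\rangle$. Since $u$ is trivial on the nonseparating curve $a_1a_2$,
$$p_{A_1A_2}(A_1-1)w=0 .$$
It remains to find one representation where this forces $w=0$. Take $A_1=n$ and $A_2=n^{-1}t$ with $t\in T$ regular. Choose $B_1,B_2\in T$ so that $C$ is regular and $[A_2,B_2]=C^{-1}z$. The map in question is then $n-1$ on $\mathfrak t$, which is invertible. ∎

## 3. The monodromy of a stratum

We use standard relations and generating sets for mapping class groups [FM]. If $\Sigma$ is a handle and $\alpha$ is a proper arc in its complement, $\Sigma_\alpha$ denotes a regular neighbourhood of $\Sigma\cup\alpha$. It is a two-holed torus.

**Lemma 5.** *There are curves $a,b$ meeting once, spanning a handle $\Sigma$, and disjoint arcs $\alpha_i$ cutting $S\setminus\Sigma$ into discs, with these properties.*

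- *$\tau_a,\tau_b\in\Gamma_{\mathcal Q}$.*
- *Each $\alpha_i$ closes up in $\Sigma$ to a curve $c_i$ that forms a 3-chain with $a$ and $b$, in some order.*
- *Each $c_i$ is a component of a multitwist in $\Gamma_{\mathcal Q}$. For the strata in Theorem B, $\tau_{c_i}\in\Gamma_{\mathcal Q}$.*

*Proof.* Call $\gamma$ a *cylinder curve* if it is the core of a flat cylinder on some $q\in\widetilde{\mathcal Q}$. Such curves exist, since square-tiled surfaces are dense. Shearing the cylinder shows that $\tau_\gamma\in\Gamma_{\mathcal Q}$.

*Every cylinder curve $\gamma$ is the core of a one-cylinder surface in $\widetilde{\mathcal Q}$.* We ignore the normalization of area. Using $SL(2,\mathbb R)$, make the cylinder horizontal and arrange that $q$ has no vertical saddle connection. Multiply the height of the cylinder by $s$, and then divide all vertical lengths by $s$. The vertical measured foliation is unchanged, and the horizontal one tends to a multiple of $\gamma$ as $s\to\infty$.

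Quadratic differentials correspond homeomorphically to filling pairs of measured foliations [GM]. So these surfaces converge to a one-cylinder surface $q'$ with core $\gamma$. The vertical foliation of $q'$ is Whitehead equivalent to that of $q$, which has no saddle connection. Hence $q'$ has at least as many zeros as $q$. No zeros have collided, so $q'\in\widetilde{\mathcal Q}$.

Now take any one-cylinder surface, with core $a$. Its horizontal saddle connections form a ribbon graph with all valences at least three. An edge is *crossing* if it appears once on the top of the cylinder and once on the bottom. Otherwise it is a *top* edge or a *bottom* edge. The two boundaries have equal length, so top edges exist if and only if bottom edges do. We can vary the twist and the edge lengths, keeping the boundary lengths equal, without leaving $\widetilde{\mathcal Q}$.

Let $e$ be a top edge and $f$ a bottom edge. The open cylinder, together with bands across $e$ and $f$, is a four-holed sphere. Make $e$ and $f$ long and all other edges short. For two twist parameters, differing by half the circumference, there is a vertical cylinder that crosses $e$ and $f$ once each and crosses no other edge. Let $\gamma,\gamma'$ be the two cores. With $a$ they form a lantern configuration. So the product of the four boundary twists of the sphere lies in $\Gamma_{\mathcal Q}$.

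If $a$ separates, choose $e$ on a cycle of the top graph. Then $\gamma$ crosses this cycle once, so it is a nonseparating cylinder curve. Starting again from $\gamma$, we may assume that $a$ is nonseparating. Then there is a crossing edge $e_0$.

A curve that crosses the cylinder once and closes up through a crossing edge is a cylinder curve: choose the twist that makes it vertical. Let $b$ be such a curve for $e_0$. The complement of the handle $\Sigma$ is a thickening of the graph with $e_0$ removed. Let the $\alpha_i$ be the arcs dual to its edges, discarding inessential or repeated ones.

For a crossing edge, let $c_i$ be a cylinder curve through it that meets $a$ once and misses $b$. For a top or bottom edge, two boundary curves of the four-holed sphere above pass through that edge. Both miss $a$, and one of them meets $b$ once; let $c_i$ be that one.

In an abelian stratum all edges are crossing. For the top stratum $\Gamma_{\mathcal Q}=\mathrm{Mod}(S)$. This gives the last assertion. ∎

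From now on $\Gamma$ is a finite-index subgroup of $\Gamma_{\mathcal Q}$.

**Lemma 6.** *Let $\Gamma\le\Delta\le\mathrm{Mod}(S)$, and let $\mathcal C$ be a set of curves such that:*

(i) *$a\in\mathcal C$.*

(ii) *If $\gamma\in\mathcal C$, then $\tau_\gamma\in\Delta$ and $\tau_\gamma\mathcal C=\mathcal C$.*

(iii) *If a component of a multitwist in $\Delta$ meets a member of $\mathcal C$ once, it belongs to $\mathcal C$.*

*Then $\mathcal C$ contains every nonseparating curve.*

*Proof.* By (iii), $b$ and all the $c_i$ lie in $\mathcal C$. Call a subsurface of positive genus *full* if all its nonseparating curves lie in $\mathcal C$. By (ii), it is full as soon as twists about its nonseparating curves in $\mathcal C$ generate its pure mapping class group modulo boundary twists. Call an arc $\alpha$ *good* if $\Sigma_\alpha$ is full. A 3-chain gives such generators for a two-holed torus, so each $\alpha_i$ is good.

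For a good arc $\alpha$, the chain relation shows that the boundary curves of $\Sigma_\alpha$ are components of a multitwist in $\Delta$.

We claim that if $\alpha,\alpha'$ are disjoint good arcs, then a neighbourhood of $\Sigma\cup\alpha\cup\alpha'$ is full.

- If their endpoints are not interlaced on $\partial\Sigma$, the neighbourhood is a three-holed torus. Its standard generators are twists about three disjoint curves and a fourth curve meeting each of them once. Each of these can be chosen in $\Sigma_\alpha$ or in $\Sigma_{\alpha'}$.
- If they are interlaced, it has genus two and one boundary component. Let $d,d'$ be boundary curves of $\Sigma_\alpha,\Sigma_{\alpha'}$. The curve $d$ meets a nonseparating curve of $\Sigma_{\alpha'}$ once, so $d\in\mathcal C$. Likewise $d'\in\mathcal C$. Close up $\alpha$ to a curve $c$ so that $b,a,c$ is a chain. Then $b,a,c,d',d$ is a 5-chain, and its twists are the Humphries generators.

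This proves the claim. Regard $\partial\Sigma$ as a puncture of $S\setminus\Sigma$. By the claim, if two sides of an ideal triangle are good, so is the third. Hence the $\alpha_i$ extend to a good ideal triangulation, and flips preserve goodness. Flips connect all ideal triangulations [Ha], so every essential arc is good.

Every nonseparating curve in $S\setminus\Sigma$ is a boundary curve of some $\Sigma_\alpha$ and meets a nonseparating curve of some $\Sigma_{\alpha'}$ once. So it lies in $\mathcal C$. Thus $\mathcal C$ contains a system of Humphries curves for $S$, and $S$ is full. ∎

## 4. Ergodicity and the algebraic hull

**Proposition 7.** *$\Gamma$ is weakly mixing on every $X_z$, and on every $X$ from §1.*

*Proof.* Let $\psi$ be a bounded $\Gamma$-invariant function on $X_z$, and let $\Delta\le\mathrm{Mod}(S)$ be its stabilizer. By (1), a multitwist in $\Delta$ acts on almost every orbit of $T^k$ as an ergodic translation. So $\psi$ is $T^k$-invariant, and hence invariant under the Dehn twist about each component.

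Lemma 6 applies to $\mathcal C=\{\gamma:\tau_\gamma\in\Delta\}$ and gives $\Delta=\mathrm{Mod}(S)$. Pickrell and Xia [PX] proved that $\mathrm{Mod}(S)$ is ergodic on each component of the character variety of any compact connected Lie group. Hence $\psi$ is constant.

Applying this to $G\times G$ and $(z,z)$ gives weak mixing. The torus factors are weakly mixing by (KZ), and weak mixing passes to products and quotients. ∎

**Proposition 8.** *Let $G$ be simple. Let $Z(x)$ be a measurable $\Gamma$-equivariant field of lines in the bundle associated with $TX$ by an algebraic representation of the symplectic group. Then $Sp(T_xX)$ fixes $Z(x)$ for almost every $x$.*

*Proof.* Let $\Delta\le\mathrm{Mod}(S)$ be the stabilizer of the field $Z$. Let $\mathfrak h(x)\subset\mathrm{Sym}^2T_xX$ be the Lie algebra of the stabilizer of $Z(x)$.

*Step 1. If a multitwist $M$ lies in $\Delta$, then $N\in\mathfrak h$ and the twist tori of its components preserve $Z$.* On a typical orbit put $\zeta(t)=(D_xt)^{-1}Z(t\cdot x)$ for $t\in T^k$. By (1),
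$$\zeta(\theta t)=(1+N)\zeta(t).$$
So the image of Haar measure under $\zeta$ is invariant under a unipotent map of a projective space. Every orbit of such a map converges to a fixed point, so the measure is carried by the fixed points. Hence $\zeta$ is $\theta$-invariant. It is therefore constant, with value fixed by $\exp(\mathbb RN)$.

*Step 2.* Call a subspace $U\subset T_xX$ *absorbed* if $\mathrm{Sym}^2U\subset\mathfrak h$. The bracket $[u^2,v^2]$ is a nonzero constant times $\omega(u,v)uv$. Therefore:
$$U,U'\text{ absorbed and }\omega(U,U')\ne0\ \Longrightarrow\ U+U'\text{ absorbed.}\tag{2}$$

*Step 3. $L_a+L_b$ is absorbed.* Let $b_m$ be the curve $ba^m$. A power of $\tau_{b_m}$ lies in $\Gamma$, so $N_a$ and all the $N_{b_m}$ lie in $\mathfrak h$. Identify $\mathrm{Sym}^2L_a$ with the symmetric operators on $\mathfrak g^A$, so that $N_a$ corresponds to the identity. For $Q\in\mathrm{Sym}^2L_a$, the pairing formulas of §2.3 show that $[Q,[N_a,N_{b_m}]]$ is a nonzero constant times $QP_m+P_mQ$. Hence all powers of $P_m$ lie in $\mathfrak h$.

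By Lemma 1(c), each eigenline $\mathbb Re$ of $P_m$ is absorbed. Exchanging the roles of $a$ and $b_m$, so is the line of $e'=b_m\otimes p_{BA^m}e$. Moreover $\omega(a\otimes v,e')=\pm\langle v,P_me\rangle$, a nonzero multiple of $\langle v,e\rangle$.

Let $U$ be an absorbed subspace of $L_a$ of maximal dimension. If $e$ is not perpendicular to $U$ in $\mathfrak g^A$, apply (2) first with $e'$ and then with $e$. This gives $e\in U$. So $U$ is invariant under every $P_m$, and $U=L_a$ by Lemma 1(c). Adding the lines $\mathbb Re'$ for $m=0$ completes the step.

*Step 4.* Since $L_a+L_b$ is not isotropic, (2) shows that there is a largest absorbed subspace $W(x)$ containing it.

Any twist torus that preserves $Z$ also preserves $W$. Indeed, $W(x)$ and $(D_xt)^{-1}W(t\cdot x)$ are both maximal absorbed subspaces. They contain $(L_a+L_b)(x)$ and $(D_xt)^{-1}(L_a+L_b)(t\cdot x)$ respectively. These two spaces pair nontrivially at $t=1$, hence for almost every $t$ by analyticity. Now apply (2).

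*Step 5.* Let $\mathcal C$ be the set of nonseparating curves $\gamma$ whose twist torus preserves $Z$ and for which $L_\gamma\subset W$. Then $a\in\mathcal C$. If $\gamma\in\mathcal C$, then $N_\gamma\in\mathrm{Sym}^2W\subset\mathfrak h$. By (1), $\tau_\gamma$ preserves both $Z$ and $W$, which gives (ii). Steps 1 and 4 and Lemma 3 give (iii).

By Lemma 6, $\mathcal C$ contains all nonseparating curves. Lemmas 3 and 4 then give $W^\omega=0$. So $\mathfrak h=\mathfrak{sp}(T_xX)$. ∎

## 5. Mixing and Lyapunov exponents

We return to the spaces $X$ of §1.

### 5.1. Coding

The Teichmüller flow on a finite cover of $\mathcal Q$ is a suspension over a full shift $(\mathcal A^{\mathbb Z},\sigma,\mathbb P)$ with countable alphabet. Write $\xi^+=(\xi_n)_{n\ge0}$ and $\xi^-=(\xi_n)_{n<0}$. We use the following properties of this coding.

- **(C1)** $\mathbb P$ is equivalent to the product of the laws of $\xi^-$ and $\xi^+$. The probability $p(I|\xi^+)$ that a finite word $I$ precedes $\xi^+$ is uniformly comparable to $\mathbb P[I]>0$. Its logarithm is Lipschitz in $\xi^+$, uniformly in $I$, for a symbolic metric with parameter $\vartheta<1$.
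- **(C2)** The roof $R(\xi^+)$ is bounded away from zero, has uniformly bounded oscillation on the cylinders $\{\xi_0=j\}$, and has an exponential moment.
- **(C3)** The section is precompact. The return map of the lifted flow is $F(\xi,x)=(\sigma\xi,f_{\xi_0}x)$, with $f_j\in\Gamma_{\mathcal Q}$. In particular $d_T(o,f_{\xi_0}o)\le R(\xi)+C$, where $o$ is a base point and $d_T$ is Teichmüller distance.
- **(C4)** The $f_j$ generate a finite-index subgroup $\Gamma$ of $\Gamma_{\mathcal Q}$.

Properties (C1)–(C3) come from the constructions in [AGY, AR]. Property (C4) comes from the theorem of [BDGGS] that loops in the Rauzy diagram generate the fundamental group of the rooted stratum component. The flow $\Phi$ is a finite-to-one factor of the suspension of $F$.

**Lemma 9.** *Let $\mathcal M\to X$ be an equivariant map of standard Borel $\Gamma$-spaces with countable fibres. Every $F$-equivariant measurable section $s(\xi,x)\in\mathcal M_x$ is almost everywhere a $\Gamma$-equivariant function of $x$ alone.*

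*Proof.* Outside a set of measure $\epsilon$, $s$ agrees with a section depending only on $x$ and $\xi_{-k},\dots,\xi_k$. Pull this section back by $F^k$. The result depends only on $(\xi^+,x)$, and still agrees with $s$ outside measure $\epsilon$. So $s$ is a function of $(\xi^+,x)$. Likewise it is a function of $(\xi^-,x)$. By (C1) it depends only on $x$, and then it is equivariant under every $f_j$. ∎

*Proof of Theorem A(1).* Lemma 9 for $X\times\{0,1\}$, together with Proposition 7, shows that $F$ is ergodic. So its suspension is ergodic. This suspension is the diagonal flow of an action of a finite cover of $SL(2,\mathbb R)$. As in [FG], Moore's theorem implies that it is mixing. ∎

### 5.2. Exponents

Give $X$ and $TX$ the metric and norm induced from $G^{2g}$. Let $\ell(f)$ be the least $L$ such that $f^{\pm1}$ are induced by automorphisms of $\pi$ sending generators to words of length at most $L$. Then $f$ is $C\ell(f)$-bi-Lipschitz on $X$, and $\|Df^{\pm1}\|\le C\ell(f)$.

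A mapping class $f$ has a representative that is $e^{C(1+d_T(o,fo))}$-bi-Lipschitz on the hyperbolic surface $o$. Hence $\log\ell(f)\le C(1+d_T(o,fo))$, and
$$\int\log\ell(f_{\xi_0})\,d\mathbb P<\infty.\tag{3}$$
So Oseledets' theorem applies. The fibre exponents of $\Phi$ are those of $F$ divided by $\int R\,d\mathbb P$.

We use Ledrappier's invariance principle [Le2, AV2]:

> Let $F$ be invertible and probability preserving, and let $\mathcal B$ be a generating $\sigma$-algebra with $F^{-1}\mathcal B\subset\mathcal B$. Suppose that a $\mathcal B$-measurable log-integrable linear cocycle has only one exponent. Then every invariant probability measure on its projective bundle, lying over the given measure, has a $\mathcal B$-measurable disintegration.

*Proof of Theorem A(2).* The space $X$ maps equivariantly to the product of the character varieties of the simple adjoint factors of $G$ and of $G/[G,G]$. This map is a local diffeomorphism almost everywhere. By (KZ), we may assume that $\mathfrak g$ is simple. A simple symplectic spectrum does not contain zero, so it suffices to prove simplicity.

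Let $T_xX=E_1\oplus\dots\oplus E_k$ be the Oseledets splitting. The forward filtration $V^+$ depends only on $(\xi^+,x)$, and the backward filtration $V^-$ only on $(\xi^-,x)$. They are opposite flags in a flag variety $\mathcal F_x$ of $Sp(T_xX)$.

*Claim. For almost every $x$, the laws of $V^\pm(\cdot,x)$ give zero mass to every proper subvariety of $\mathcal F_x$.*

Consider $V^+$. Let $d$ be the least dimension of an irreducible subvariety that has positive mass for a positive-measure set of $x$. Let $\mathcal M_x$ be the set of irreducible $d$-dimensional subvarieties of positive mass. Distinct members intersect in null sets, so $\mathcal M_x$ is countable.

By (C1), $Df_j^{-1}\mathcal M_{f_jx}\subset\mathcal M_x$. So the event that $V^+$ lies in a member of $\mathcal M_x$ contains its $F$-preimage, and is conull by ergodicity. The member containing $V^+$ is an $F$-equivariant section of the $\Gamma$-saturation of $\mathcal M$. By Lemma 9 it is a $\Gamma$-equivariant function of $x$.

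A subvariety is determined by the equations of some degree that it satisfies, and hence by a line in an algebraic representation. By Proposition 8 our subvariety is $Sp(T_xX)$-invariant, so it equals $\mathcal F_x$. The argument for $V^-$ is the same. This proves the claim.

Suppose that $\dim E_i\ge2$. Choose an invariant probability measure on the projective bundle of $E_i$, over $\mathbb P\times\nu$, with disintegration $m(\xi,x)$. There are canonical identifications $\mathrm{gr}_iV^+\cong E_i\cong\mathrm{gr}_iV^-$. Apply the invariance principle to $F$ and to $F^{-1}$. Viewed on $\mathrm{gr}_iV^+$, the measure $m$ depends only on $(\xi^+,x)$. Viewed on $\mathrm{gr}_iV^-$, it depends only on $(\xi^-,x)$.

If $k=1$, then $m=m(x)$ is $\Gamma$-equivariant. Average $(D_xt)^{-1}m(t\cdot x)$ over the twist torus of $a$. By (1), the average is invariant under a power of $1+N_a$, so it is carried by $\ker N_a$. Hence the span of the support of $m(x)$ is a proper, nonzero, equivariant subspace. This contradicts Proposition 8.

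Let $k>1$, and fix a typical $(\xi,x)$. Let $L$ be the Levi subgroup stabilizing both $V^+$ and $V^-$, and let $U^\pm$ be the unipotent radicals of their stabilizers. An independently chosen past and future give flags $uV^-$ and $vV^+$, with $u\in U^+$ and $v\in U^-$. By (C1), all four pairs of a past and a future are typical. In particular $uV^-$ and $vV^+$ are opposite, so
$$u^{-1}v\in U^-\,l(u,v)\,U^+\quad\text{for a unique }l(u,v)\in L .$$
The composite of the canonical identifications
$$\mathrm{gr}_iV^+\to\mathrm{gr}_i(uV^-)\to\mathrm{gr}_i(vV^+)\to\mathrm{gr}_iV^-\to\mathrm{gr}_iV^+$$
is $l(u,v)^{-1}|_{E_i}$. Therefore $l(u,v)$ preserves $m(\xi,x)$ almost surely.

The group $L$ acts on $E_i$ as $GL(E_i)$ or $Sp(E_i)$. By Furstenberg's lemma, the stabilizer of a probability measure on a projective space is projectively compact or virtually reducible. So the stabilizer of $m$ in $L$ lies in an algebraic subgroup $L'$ of smaller dimension. By the claim, $l(u,v)\in L'$ wherever it is defined.

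Take the mixed derivative at $u=v=1$. It shows that $\mathrm{Lie}(L')$ contains the $\mathfrak l$-component of $[\mathfrak u^+,\mathfrak u^-]$. An element of $\mathfrak l$ that is Killing-orthogonal to this component commutes with $\mathfrak u^+$ and $\mathfrak u^-$. These generate the simple algebra $\mathfrak{sp}(T_xX)$, so the element is zero. Hence $\mathrm{Lie}(L')=\mathfrak l$, a contradiction. ∎

## 6. The Bernoulli property

Write the time-one map of the suspension as $(q,x)\mapsto(\varphi q,f_qx)$, with fibre iterates $f_q^n$. The analogue of (3) holds for $f_q$.

The Teichmüller flow on $\mathcal Q$ is Bernoulli with finite entropy, by Veech's work and Pesin theory; see [Ve] and [FG, §4.2]. The map $\varphi$ is a mixing finite extension of its time-one map, so $\varphi$ is Bernoulli by [Ru].

**Lemma 10.** *For almost every $q$, the space $X$ is, modulo a null set, a countable union of sets $\Lambda$ with Borel maps $\pi^s,\pi^u$ to discs such that:*

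(a) *For some $C,c>0$, $\mathrm{dist}(f_q^nx,f_q^nx')\le Ce^{-c|n|}$ for all $n\ge0$ if $\pi^sx=\pi^sx'$, and for all $n\le0$ if $\pi^ux=\pi^ux'$.*

(b) *$(\pi^s,\pi^u)_*(\nu|_\Lambda)$ is absolutely continuous with respect to the product of the Lebesgue measures.*

*Proof.* We first deal with the singularities of $X$. The representations whose centralizer is the centre give an invariant, conull, semialgebraic manifold $X^\circ\subset X$. Let $D(x)=\min(1,\mathrm{dist}(x,X\setminus X^\circ))$. By the Łojasiewicz inequality, there are slice charts at $x$ of radius at least $cD(x)^C$. In these charts the first two derivatives of $f^{\pm1}$ are bounded by a power of $C\ell(f)/(D(x)D(fx))$.

Also $|\log D(fx)-\log D(x)|\le\log(C\ell(f))$. By (3) and the ergodic theorem, $\frac1n\log D(f^n_qx)\to0$ almost everywhere. So chart sizes and $C^2$ bounds are subexponential along almost every orbit.

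By Theorem A(2), we may pass to Lyapunov charts of subexponential size in which the maps are $C^1$-close to hyperbolic linear maps. The graph transform gives local stable and unstable discs. On each compact Pesin set they have uniform size, are uniformly transverse, vary continuously, and contract as in (a).

Their holonomies are absolutely continuous. This is Pesin's theorem; see [KS] for maps with singularities and [LQ] for random maps. We recall the argument, which uses only these charts. Let $h:D_1\to D_2$ be a stable holonomy between transversals, let $K$ be a compact subset of its domain, and let $\lambda$ be the least positive exponent. For $p\in K$, the pieces of $f_q^nD_1$ and $f_q^nD_2$ through $f_q^np$ and $f_q^nhp$ are graphs in the $n$-th chart. They are at distance $O(e^{-\lambda n/2})$ and have exponentially close tangent spaces.

Cover $f_q^nK$, with bounded multiplicity, by balls of radius $e^{-\lambda n/4}$ in $f^n_qD_1$ centred on $f^n_qK$. Holonomy sends the part of $f_q^nK$ in each ball into a ball of three times the radius in $f_q^nD_2$. At each time $j\le n$, the preimages of the two balls, with their tangent spaces, are exponentially close in $j$. So the two Jacobians of $f_q^n$ have bounded ratio. Summing and letting $n\to\infty$ gives $\mathrm{vol}(hK)\le C\,\mathrm{vol}(K)$.

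Take $\Lambda$ to be a small piece of a Pesin set. Let $\pi^s,\pi^u$ be the projections along stable and unstable discs to fixed transversals. Absolute continuity of unstable holonomy and Fubini's theorem show that $\pi^u_*(\nu|_\Lambda)$ and the conditional measures on unstable discs are absolutely continuous. Absolute continuity of stable holonomy shows that $\pi^s$ sends these conditional measures to absolutely continuous measures. This gives (b). ∎

*Proof of Theorem A(3).* Let $\mathcal P$ be a finite partition of $X$ such that the points within $\epsilon$ of an atom other than their own have measure $O(\epsilon)$. Balls of generic radii give an increasing sequence of such partitions with diameters tending to zero.

Fix a typical $q$. Let $Y_n(x)$ be the atom containing $f^n_qx$, and put $Y^-=(Y_n)_{n\le0}$ and $Y^+=(Y_n)_{n>0}$.

*The joint law of $(Y^-,Y^+)$ is absolutely continuous with respect to the product of its marginals.* By Borel–Cantelli, for almost every $x\in\Lambda$ there is $n_0(x)$ such that the ball of radius $Ce^{-c|n|}$ about $f_q^nx$ lies in one atom whenever $|n|\ge n_0$. Split $\Lambda$ into countably many pieces according to $n_0$ and $(Y_n)_{|n|<n_0}$.

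On each piece, $Y^+$ is a function of $\pi^s$ and $Y^-$ is a function of $\pi^u$. By Lemma 10(b), the joint law is a countable sum of measures, each absolutely continuous with respect to a product. So it is absolutely continuous with respect to a single product measure, and hence with respect to the product of its own marginals.

*The tail of $Y^+$ is trivial.* By the relative Rokhlin–Sinai theorem, the tails of $Y^+$ and $Y^-$ coincide modulo $\nu$. Both are the fibre of the Pinsker algebra of the process relative to $\varphi$.

Suppose that this common algebra has a nonatomic part of mass $c>0$. Cut that part into $m$ equal events, and express each both as a past event $A_j^-$ and as a future event $A_j^+$. Then $\bigcup_jA_j^-\times A_j^+$ has joint measure $c$ and product measure $c^2/m$. For large $m$ this contradicts absolute continuity.

So the tail is atomic. The triples $(q,x,x')$ with $x,x'$ in the same atom form an invariant set of positive measure in the fibre square. The fibre square is mixing, by the proof of A(1) for $G\times G$. Hence there is only one atom.

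Apply the reverse martingale theorem to the density of the joint law. It gives
$$\beta_q(k):=\big\|\mathrm{law}(Y^-,(Y_n)_{n\ge k})-\mathrm{law}(Y^-)\otimes\mathrm{law}((Y_n)_{n\ge k})\big\|_{TV}\longrightarrow0 .$$
The mean $\bar d$-distance between the law of $(Y_1,\dots,Y_n)$ given $(q,Y^-)$ and its law given $q$ is at most $k/n+\int\beta_q(k)\,dq$. So $\mathcal P$ is very weak Bernoulli relative to $\varphi$.

By Thouvenot's theorem [Th, Ki], the factor generated by the base and $\mathcal P$ is the direct product of $\varphi$ with a Bernoulli shift. It is therefore Bernoulli. Increasing limits and factors of Bernoulli systems are Bernoulli, and a flow with Bernoulli time-one map is a Bernoulli flow [Or]. This completes the proof. ∎

## 7. Spectral gap and exponential mixing

Assume the hypotheses of Theorem B. A unitary representation $\kappa$ on $\mathcal H$ is *amenable* if $B(\mathcal H)$ has a conjugation-invariant state [Be]. A nonamenable representation has no almost invariant vectors. Nonamenability passes to subrepresentations, finite direct sums, tensor products with arbitrary representations, and restrictions to normal subgroups with amenable quotient.

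### 7.1. The gap on the fibre

Write $\Sigma_i=\Sigma_{\alpha_i}$. By Lemma 5, $\Gamma_{\mathcal Q}$ contains the twist about every nonseparating curve of $\Sigma_i$, and the product of its two boundary twists. It acts transitively on the handles in $\Sigma_i$. Below, a *translate* is an image under $\Gamma_{\mathcal Q}$.

**Lemma 11.** *Let $\rho$ be a representation in $\mathrm{Aff}(\mathbb C)$, or a possibly twisted representation in $SU(2)$. If $\rho$ is abelian on every translate of $\Sigma$, then it is abelian.*

*Proof.* The three handle groups in the proof of Lemma 4 show that $\rho$ is abelian on every translate of every $\Sigma_i$. The groups $\pi_1\Sigma_i$ generate the fundamental group. So, unless $\rho$ is central, some nonseparating curve in some $\Sigma_i$ has noncentral image. After translating the configuration, we may assume that this curve is $a$. Then the whole image centralizes $\rho(a)$, and in both groups that centralizer is abelian. ∎

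**Proposition 12.** *The representation of $\Gamma$ on $L^2_0(X)$ is nonamenable.*

This implies Theorem B(1).

*Proof.* By §2.1 it suffices to treat the torus $H^1(S;\mathbb R/\mathbb Z)$ and the spaces $X_{\pm1}$ for $SU(2)$. Let $X^\circ$ be the whole torus or the manifold of irreducible characters. Suppose that there is an invariant state $m$, and extend it to $B(L^2(X))$ by compression.

*Step 1. $m(\chi)>0$ for some nonnegative $\chi\in C_c^\infty(X^\circ)$.* Only $X_1$ needs an argument, since otherwise $X^\circ$ is compact. To $x=[\rho]\in X^\circ$ attach the projective classes of the functions
$$\ell_1(\gamma)=4-\mathrm{tr}^2\rho(\gamma)\quad(\gamma\in\pi),\qquad\ell_2(\gamma)=2-\mathrm{tr}\rho(\gamma)\quad(\gamma\in[\pi,\pi]).$$
Their square roots are subadditive and conjugation invariant. So each value is bounded by a constant times the sum of the values on generators, or on commutators of generators. The closure $\widehat X$ of $\{(x,[\ell_1],[\ell_2])\}$ is therefore an equivariant compactification of $X^\circ$, in the style of Morgan and Shalen.

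The state $m$ gives an invariant probability measure on $\widehat X$. By Poincaré recurrence, it suffices to show that each boundary point fails to recur under some element of $\Gamma$.

Over a central representation, $\ell_1$ is a nonzero semidefinite quadratic form on $H_1(S;\mathbb R)$. It is positive on one of $a,b,c_i$, say $\gamma$. If $\beta$ meets $\gamma$ once, then $\ell_1(\tau_\gamma^n\beta)/\ell_1(\gamma)\to\infty$. So the point does not recur.

Now let irreducible representations tend to a noncentral $\mathrm{diag}(\lambda,\lambda^{-1})$. Keep one generator with noncentral limit diagonal, and divide the off-diagonal entries by their maximum over the generators. A subsequence yields a nonabelian affine action $w\mapsto\lambda^2(\gamma)w+u(\gamma)$ on $\mathbb C$, with $[\ell_2]=[|u|^2]$.

By Lemma 11, $u(c)\ne0$ for the boundary $c$ of some translate of $\Sigma$. So the affine action is nonabelian on both sides of $c$, and $\lambda^2$ is nontrivial on both sides. The twist $\tau_c$ lies in $\Gamma_{\mathcal Q}$, and $u\circ\tau_c^n=u+nv$. Here $v$ is zero on one side of $c$ and is $\pm(1-\lambda^2)u(c)$ on the other. This $v$ is not a coboundary, so $v(\gamma)\ne0$ for some $\gamma\in[\pi,\pi]$. Then $\ell_2(\tau_c^n\gamma)/\ell_2(c)\to\infty$, and again the point does not recur.

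*Step 2. The projective tangent bundle of $X^\circ$ has an invariant probability measure.* On compact operators, $m$ is given by a positive trace-class operator on $L^2_0(X)$ commuting with $\Gamma$. That operator is zero, by weak mixing.

So on classical pseudodifferential operators of order zero with compactly supported kernels, $m$ depends only on the principal symbol. It defines a positive measure of mass at most one on the cosphere bundle. This measure is invariant because symbols transform naturally under diffeomorphisms, and it is nonzero by Step 1. Identify $T^*X^\circ$ with $TX^\circ$ by $\omega$.

*Step 3. No such measure exists.* For the torus this follows from (KZ) and Furstenberg's lemma.

For $SU(2)$, choose a point $(x,[u])$ that recurs under every element of $\Gamma$. Let $M\in\Gamma$ be a multitwist with positive even exponents. Formula (1) remains valid when some $\rho(\delta_i)$ are central. Such a component contributes no torus element, and contributes $N_{\delta_i}u=\delta_i\otimes u(\delta_i)$ by the Picard–Lefschetz formula. Recurrence forces $Nu=0$. Hence
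$$0=|\omega(Nu,u)|=\sum n_i|p_{\rho(\delta_i)}u(\delta_i)|^2 ,$$
and $d\,\mathrm{tr}_{\delta_i}(u)=0$ for every $i$. Thus $u$ annihilates the traces of all nonseparating curves and all boundary curves of every translate of every $\Sigma_i$.

By Lemma 11 we may assume that $\rho$ is irreducible on $\Sigma$. The traces of $a,b,ab$ are local coordinates on the characters of $\Sigma$, so we may take $u=0$ on $\pi_1\Sigma$.

Close up $\alpha_i$ along $\partial\Sigma$ to a boundary loop $x_i$ of $\Sigma_i$. With suitable signs, $x_ia^{\pm1}$, $x_ib^{\pm1}$ and $x_i(ab)^{\pm1}$ are nonseparating curves of $\Sigma_i$. So
$$\mathrm{tr}\big(u(x_i)\rho(x_i)w\big)=0\quad\text{for }w=1,\ A^{\pm1},\ B^{\pm1},\ (AB)^{\pm1}.$$
These four elements span the quaternions, so $u(x_i)=0$. Since $\pi_1\Sigma$ and the $x_i$ generate $\pi$, we get $u=0$. This is a contradiction. ∎

### 7.2. From the fibre to the flow

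Let $\kappa$ be the representation of $\Gamma_{\mathcal Q}$ on $\mathcal H=L^2_0(X)$. For a word $I=j_0\cdots j_{n-1}$ put $f_I=f_{j_{n-1}}\cdots f_{j_0}$, and put $f^{(n)}=f_{\xi_0\cdots\xi_{n-1}}$.

**Lemma 13.** *There are $C,c>0$ such that, for all $u,v\in\mathcal H$,*
$$\int|\langle\kappa(f^{(n)})u,v\rangle|^2\,d\mathbb P\le Ce^{-cn}\|u\|^2\|v\|^2 .$$

*Proof.* Let $\kappa'=\kappa\otimes\bar\kappa$. On Lipschitz functions of $\xi^+$ with values in $\mathcal H\otimes\bar{\mathcal H}$, define the transfer operator by
$$\mathcal L^n\psi(\xi^+)=\sum_{|I|=n}p(I|\xi^+)\,\kappa'(f_I)\,\psi(I\xi^+).$$
The integral in the lemma equals $\int\langle\mathcal L^n(u\otimes\bar u),v\otimes\bar v\rangle\,d\mathbb P$. By (C1),
$$\|\mathcal L^n\psi\|_\infty\le\|\psi\|_\infty,\qquad\mathrm{Lip}(\mathcal L^n\psi)\le C_0\|\psi\|_\infty+\vartheta^n\mathrm{Lip}(\psi).$$
It suffices to show that a power of $\mathcal L$ contracts the norm $\max(\|\psi\|_\infty,\mathrm{Lip}(\psi)/(4C_0))$.

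Let $\Gamma'$ be generated by the $f_J^{-1}f_{J'}$ with $|J|=|J'|$. Fix a letter $j$. The groups $f_j^n\Gamma'f_j^{-n}$ increase to a normal subgroup of $\Gamma$ with cyclic quotient. By Proposition 12, that subgroup has no almost invariant vectors in $\kappa'$. A finite subset witnesses this, and it lies in a conjugate of $\Gamma'$. So there are $\eta>0$ and a finite set $\mathcal J$ of words of one length $k$ with
$$\max_{J,J'\in\mathcal J}\|\kappa'(f_J)w-\kappa'(f_{J'})w\|\ge\eta\|w\|\quad\text{for all }w .$$

Fix a word $I$ of large length $n$, and let $\psi$ have norm at most one. The vectors $\psi(IJ\xi^+)$, $J\in\mathcal J$, differ by at most $4C_0\vartheta^n$. So among the vectors $\kappa'(f_{IJ})\psi(IJ\xi^+)$, either one has norm at most $1/2$, or two are at least $\eta/4$ apart. Their weights in $\mathcal L^{n+k}\psi$ are bounded below. Uniform convexity gives $\|\mathcal L^{n+k}\psi\|_\infty\le1-\eta'$, with $\eta'>0$ independent of $\psi$. Also $\mathrm{Lip}(\mathcal L^{n+k}\psi)\le2C_0$. This is the required contraction. ∎

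*Proof of Theorem B(2).* By [AGY, Appendix B], an ergodic action of $SL(2,\mathbb R)$ has a spectral gap if a dense set of $SO(2)$-invariant mean-zero functions has correlations decaying at a common exponential rate. Conversely, a gap gives the stated decay by Ratner's theorem [Rat]. The summand $L^2_0(\mathcal Q)$ has a gap by [AGY, AR].

In the orthogonal complement of $L^2(\mathcal Q)$, the functions
$$\psi(q,x)=\sum_{f\in\Gamma_{\mathcal Q}}\chi(fq)\,u(fx),\qquad u\in\mathcal H,\quad\chi\in C_c(\widetilde{\mathcal Q})\ \ SO(2)\text{-invariant},$$
span a dense subspace of the $SO(2)$-invariant vectors. Take two of them, $\psi$ and $\psi'$, built from $u$ and $u'$.

At height $s$ in the suspension, $\psi$ is a bounded linear combination of boundedly many vectors $\kappa(f)u$ with $d_T(o,fo)\le s+C$. The number of such mapping classes is $O(e^{hs})$, where $h=6g-6$ [ABEM].

Consider orbit segments of length $t$. Discard those with fewer than $\epsilon_1t$ returns to the section, and those that begin or end above height $\epsilon_2t$. By (C1) and (C2), $\int\exp(\epsilon\sum_{i<n}R\circ\sigma^i)\,d\mathbb P\le C^n$ for some $\epsilon>0$. So, for small $\epsilon_1$ and any $\epsilon_2>0$, the discarded set has exponentially small measure. Its contribution to $\langle\psi\circ\Phi_t,\psi'\rangle$ is exponentially small, because the fibre norms of $\psi$ and $\psi'$ are bounded.

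By Lemma 13 and Cauchy–Schwarz, the remaining contribution is at most
$$C\,t\,e^{2h\epsilon_2t}\sum_{n\ge\epsilon_1t}e^{-cn/2}\,\|u\|\,\|u'\| .$$
Choose $\epsilon_2<c\epsilon_1/(8h)$. The correlations then decay exponentially, at a rate independent of $\psi$ and $\psi'$. ∎
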